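# Sharp Strichartz estimates and invariant Gibbs dynamics for the cubic Schrödinger equation with white noise potential on $\mathbb T^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+\xi$ be the Anderson Hamiltonian with white noise potential on the square two-torus. We prove that the renormalized defocusing cubic Schrödinger equation for $H$ has global solutions for almost all Gibbs data, and that the Gibbs measure is invariant. We also prove the flat Strichartz estimates for $e^{-itH}$, up to an arbitrarily small loss, and local well-posedness in $H^s$ for all $0<s<1$. The starting point is a pointwise bound on the Fourier coefficients of all eigenfunctions of $H$, obtained by the random resolvent method of Bringmann and Rodnianski.

## 1. Introduction

Give $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ its normalized Lebesgue measure. Let $\xi=\sum_n\xi_ne^{in\cdot x}$ be real white noise: the $\xi_n$ are standard Gaussians, independent apart from $\xi_{-n}=\overline{\xi_n}$. The letters $M,N,N_i$ denote elements of $\{1,2,4,\dots\}$. The Anderson Hamiltonian [AC] is the norm resolvent limit $H$ of
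$$H_M=-\Delta+\xi^M+c_M+m,\qquad \xi^M=\sum_{|n|\le M}\xi_ne^{in\cdot x},\qquad c_M=\sum_{0<|n|\le M}|n|^{-2}.$$
Here $m=m(\xi)$ is any constant for which $H\ge1$.

Let $(f_j)$ be a real orthonormal eigenbasis, with $Hf_j=\lambda_jf_j$. Let $\mathcal H^s$ be the space with norm $\|H^{s/2}u\|_{L^2}$. For $|s|<1$ it equals the Sobolev space $H^s$. Put $J_N=\{j:N^2\le\lambda_j<4N^2\}$, let $Q_N$ be the corresponding spectral projection, and let $\Pi_M=\sum_{N\le M}Q_N$.

### 1.1. Previous results

To my knowledge, the best known results are the following.

* **Strichartz estimates.** Mouzard and Zachhuber [MZ] proved the $L^4_{t,x}$ estimate with a loss of $\frac14+\varepsilon$ derivatives on closed surfaces. On $\mathbb T^2$, Zachhuber [Z] proved the $L^p_{t,x}$ estimate with loss $1-\frac3p+\varepsilon$ for $p\ge4$. He reports that an earlier proof of an $\varepsilon$ loss contained an error, and asks whether the loss can be reduced on the torus. Without the potential the loss is $1-\frac4p+\varepsilon$ [B93].
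* **Well-posedness.** After work on more regular data [DW, GUZ, TV], the cubic equation was shown to be locally well-posed in $H^s$ for $\frac12<s<1$ [MZ, Z]. See [MZ2] for a recent account.
* **Gibbs dynamics.** Bourgain [B96] treated the cubic equation on $\mathbb T^2$ without potential. Lindstrom [L] recently extended this to potentials in $H^{2+}$; white noise lies only in $H^{-1-}$. With a white noise potential, invariance was known for the one-dimensional Schrödinger equation [DM] and the two-dimensional wave equation [BDZ].
* **Spectrum.** The leading-order Weyl law is due to Mouzard [M].

### 1.2. New results

All statements hold for almost every $\xi$, with constants depending on $\xi$.

**Theorem 1.** *Let $\varepsilon>0$.*

*(a) For all $j$ and all $n\in\mathbb Z^2$,*
$$|\widehat{f_j}(n)|\lesssim\frac{(\lambda_j\langle n\rangle)^\varepsilon}{\langle\lambda_j-|n|^2\rangle}.\tag{1.1}$$

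*(b) For $q<\infty$ we have $\|f_j\|_{L^q}\lesssim\lambda_j^\varepsilon$. For $\lambda\geq1$,*
$$\#\{j:\lambda_j\le\lambda\}=\#\{n\in\mathbb Z^2:|n|^2\le\lambda\}+O(\lambda^\varepsilon).$$

*(c) For $4\le p<\infty$ and $s>1-\frac4p$,*
$$\|e^{-itH}\phi\|_{L^p([0,1]\times\mathbb T^2)}\lesssim\|\phi\|_{H^s}.$$
*This estimate fails for $s<1-\frac4p$.*

Part (c) answers Zachhuber's question. Define $\|u\|_{Y^{s,b}}=\|e^{itH}u\|_{H^b(\mathbb R;\mathcal H^s)}$, and let $Y^{s,b}(I)$ be the space of restrictions to an interval $I$.

**Theorem 2.** *Let $0<s<1$. There is $b>\frac12$ such that for every $R$ there is an interval $I=[-\tau,\tau]$ with the following property. If $\|\phi\|_{H^s}\le R$, then*
$$i\partial_tu=Hu\pm|u|^2u,\qquad u(0)=\phi,$$
*has a unique solution in $Y^{s/2,b}(I)$. The solution lies in $C(I;H^s)$, and $\phi\mapsto u$ is continuous from this ball of $H^s$ to $C(I;H^s)$.*

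The threshold $s=0$ is the scaling-critical regularity.

Let $\mu$ be the law of $\sum_j\lambda_j^{-1/2}g_jf_j$, where the $g_j$ are independent standard complex Gaussians, independent of $\xi$. Put
$$\sigma_M=\sum_{\lambda_j<4M^2}\lambda_j^{-1},\qquad V_M(u)=\frac12\int\big(|\Pi_Mu|^4-4\sigma_M|\Pi_Mu|^2+2\sigma_M^2\big)\,dx.$$
Let $\nu_M$ be the probability measure proportional to $e^{-V_M}\mu$. Let $\Psi_M(t)$ be the flow of
$$i\partial_tu=Hu+\Pi_M\big[(|\Pi_Mu|^2-2\sigma_M)\Pi_Mu\big].$$
The counterterm $\sigma_M$ does not depend on $x$.

**Theorem 3.**

*(a) The measures $\nu_M$ converge in total variation to a probability measure $\nu$ equivalent to $\mu$.*

*(b) For $\nu$-almost every $\phi$, the sequence $\Psi_M(t)\phi$ converges in $C([-T,T];H^{-\delta})$ for all $T,\delta>0$. The limit $u(t)=\Psi(t)\phi$ satisfies*
$$i\partial_tu=Hu+\lim_{M\to\infty}(|\Pi_Mu|^2-2\sigma_M)\Pi_Mu\quad\text{in }\mathcal D'(\mathbb R;\mathcal H^{-3}).$$
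*Moreover, $\mathfrak m=\lim_M(\|\Pi_M\phi\|_2^2-\sigma_M)$ exists, and $u-e^{-2it\mathfrak m}e^{-itH}\phi\in C(\mathbb R;H^{1/14})$.*

*(c) Each $\Psi(t)$ preserves $\nu$. For all $t,t'$, we have $\Psi(t+t')=\Psi(t)\Psi(t')$ $\nu$-almost everywhere.*

### 1.3. Method

Bringmann and Rodnianski [BR] study a wave equation in which the interaction with a rough random coefficient has no smoothing, so that a finite paracontrolled expansion fails. They regard the interaction as a random operator, bound it by random tensor estimates and lattice point counting, and invert it. They then use the independence of this resolvent from the Gaussian input.

We apply this idea to multiplication by $\xi$ near each energy level of $-\Delta$, and obtain (1.1). The bound (1.1) transfers Bourgain's counting arguments to the eigenbasis of $H$, where the data are independent Gaussians.

The transfer loses $N^\varepsilon$ in the highest frequency, which prevents a direct contraction argument. We recover this loss by pairing a weaker $Y^{s,b}$ estimate with an energy estimate, in the spirit of [IKT]. The globalization is Bourgain's argument [B96].

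In Sections 2–4, $\varepsilon>0$ is arbitrarily small and may change from line to line.

## 2. Eigenfunctions

### 2.1. Tools

The divisor bound gives, uniformly in $\lambda\in\mathbb R$ and $R\ge1$,
$$\#\{n\in\mathbb Z^2:|n|^2=k\}\lesssim\langle k\rangle^\varepsilon,\qquad\sum_{|n|\le R}\langle|n|^2-\lambda\rangle^{-1}\lesssim R^\varepsilon.\tag{2.1}$$

For an array $T$, let $\|T\|_{x\to y}$ be its $\ell^2$ operator norm from the indices $x$ to the indices $y$. We use the following form of the random tensor estimate of Deng, Nahmod and Yue [DNY]; see also [K].

**Lemma 2.1.** *Let $1\le|Z|\le3$. Let $T_{xyj_Z}$ be a deterministic array, each of whose indices takes at most $D$ values. For each $i\in Z$, let $g^\pm_{j_i}$ denote a fixed choice of $g_{j_i}$ or $\overline{g_{j_i}}$. Then for every $p<\infty$,*
$$\Big\|\,\Big\|\sum_{j_Z}T_{xyj_Z}:\!\prod_{i\in Z}g_{j_i}^\pm\!:\Big\|_{x\to y}\Big\|_{L^p}\lesssim D^\varepsilon\max_{Z'\subset Z}\|T\|_{xj_{Z'}\to yj_{Z\setminus Z'}}.$$
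*The colons denote the Wick product.*

*Proof.* Let $d=|Z|$ and write $g=d^{-1/2}\sum_{i\in Z}g^{(i)}$ with independent copies $g^{(i)}$. The Wick product equals $d^{d/2}\,\mathbb E[\prod_i(g^{(i)}_{j_i})^\pm\mid g]$. By Jensen's inequality, it suffices to treat the product of the independent copies.

For $p\ge2$, the noncommutative Khintchine inequality [LP] states that
$$\Big(\mathbb E\Big\|\sum g_jA_j\Big\|_{\mathfrak S_p}^p\Big)^{1/p}\lesssim_p\Big\|\Big(\sum A_jA_j^*\Big)^{1/2}\Big\|_{\mathfrak S_p}+\Big\|\Big(\sum A_j^*A_j\Big)^{1/2}\Big\|_{\mathfrak S_p}.$$
The two terms are the Schatten norms of the matrices obtained by adjoining $j$ to the input or to the output indices. Apply this $d$ times. Then use $\|\cdot\|\le\|\cdot\|_{\mathfrak S_p}\le D^{4/p}\|\cdot\|$ and take $p$ large. ∎

The next lemma is a quantitative form of a known construction [HL, MO].

**Lemma 2.2.** *There is $\theta\in(0,1)$ such that almost surely, if $m$ is large enough, then $H_M\ge1$ and $\|H_M^{-1}-H^{-1}\|_{L^2\to L^2}\lesssim M^{-\theta}$. Also, $\mathcal H^s=H^s$ for $|s|<1$.*

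*Proof.* Let $X_M$ be the mean-zero solution of $\Delta X_M=\xi^M-\xi_0$, and let $\Xi_M=|\nabla X_M|^2-c_M$. Wick's formula gives
$$\mathbb E|\widehat\Xi_{2M}(l)-\widehat\Xi_M(l)|^2\lesssim\sum_{|n|>M}|n|^{-2}\langle n-l\rangle^{-2}\lesssim M^{-1/8}\langle l\rangle^{-7/4}.$$
By stationarity, hypercontractivity, Besov embedding and Borel–Cantelli, $\Xi_M$ converges almost surely in $C^{-1/4}$ at a polynomial rate. In the same way, $X_M\to X$ at a polynomial rate in every $C^\gamma$ with $\gamma<1$.

Integration by parts gives
$$\langle H_Me^{X_M}v,e^{X_M}v\rangle=\int e^{2X_M}\big(|\nabla v|^2+(m+\xi_0-\Xi_M)|v|^2\big).$$
We have $|\int F|v|^2|\lesssim\|F\|_{C^{-1/4}}\|v\|_{H^{1/2}}^2$. So for large $m$ these forms are uniformly coercive on $H^1$, and $H_M\geq 1$. The associated operators $B_M:H^1\to H^{-1}$ converge in norm at a polynomial rate. Hence so does $H_M^{-1}=e^{X_M}B_M^{-1}e^{X_M}$.

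The form domain of $H$ is $e^XH^1$. Interpolation gives $\mathcal H^s=e^XH^s=H^s$ for $0\le s<1$, and duality gives the remaining cases. ∎

### 2.2. The random resolvent

Fix $\delta\in(0,\frac1{10})$ and put $\eta=M^\delta$. For an integer $1\le k\le M$, let $D=D_{k,M}$ be the Fourier multiplier with symbol
$$d_n=\big||n|^2-k+i\eta\big|^{-1/2}.$$

**Proposition 2.3.** *Almost surely, $\|D\xi^MD\|_{L^2\to L^2}\le\frac12$ for all large $M$ and all $1\le k\le M$.*

*Proof.* Almost surely $|\xi_l|\lesssim\langle l\rangle^\varepsilon$, so $\|\xi^M\|_\infty\lesssim M^{2+\varepsilon}$. Let $P$ project onto frequencies $|n|\le M^3$. Since $\|D\|\le1$ and $\|(1-P)D\|\lesssim M^{-3}$, it suffices to treat
$$PD\xi^MDP=\sum_{|l|\le M}\xi_lA_l,\qquad A_l=PDe^{il\cdot x}DP.$$
The operators $\sum A_lA_l^*$ and $\sum A_l^*A_l$ are diagonal. By (2.1), their entries are at most
$$\sup_nd_n^2\sum_{|n'|\le M^3}d_{n'}^2\lesssim M^{-\delta+\varepsilon}.$$
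Split the sum into the term $l=0$ and two half-lattices, on each of which the $\xi_l$ are independent. Lemma 2.1 shows that every $L^p$ norm of $\|PD\xi^MDP\|$ is $O_p(M^{-\delta/4})$. Markov's inequality, a union bound over $k$ and Borel–Cantelli finish the proof. ∎

*Proof of Theorem 1(a).* The statement is unchanged if $m$ is increased, so we may use Lemma 2.2. Let $Hf=\lambda f$ with $\|f\|_2=1$. Fix $n$ and put $k=\lfloor\lambda\rfloor$. Choose $M\sim(\lambda\langle n\rangle)^{2/\theta}$, with $M\ge\max(k,|n|)$ and large enough for Proposition 2.3.

Set $g=\lambda H_M^{-1}f\in H^2$. Then
$$\|g-f\|_2\lesssim\lambda M^{-\theta}\lesssim(\lambda\langle n\rangle^2)^{-1},\qquad(H_M-\lambda)g=\lambda(f-g).\tag{2.2}$$
Since $c_M\lesssim\log(2M)\lesssim\eta$, it follows that
$$(-\Delta-k+i\eta)g+\xi^Mg=r,\qquad\|r\|_2\lesssim\eta.\tag{2.3}$$
The operator $U=D(-\Delta-k+i\eta)D$ is unitary, and (2.3) reads $(U+D\xi^MD)D^{-1}g=Dr$. By Proposition 2.3,
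$$\|D^{-1}g\|_2\le2\|Dr\|_2\lesssim\eta^{1/2}.$$
Cauchy–Schwarz and (2.1) now give
$$|\widehat{\xi^Mg}(n)|\le\max_{|l|\le M}|\xi_l|\Big(\sum_{|n'|\le2M}d_{n'}^2\Big)^{1/2}\|D^{-1}g\|_2\lesssim\eta.$$
Taking the $n$th Fourier coefficient in (2.3), we obtain $|\widehat g(n)|\lesssim M^\delta\langle|n|^2-\lambda\rangle^{-1}$. By (2.2), the same bound holds for $\widehat f(n)$. Since $\delta$ is arbitrarily small, (1.1) follows. ∎

*Proof of Theorem 1(b).* The $L^q$ bound follows from (1.1), (2.1) and the Hausdorff–Young inequality.

Put $k_j=\lfloor\lambda_j\rfloor$ and fix $\delta>0$. If $k_j=k$ is large, then by (1.1) at least half of $\sum_n|\widehat{f_j}(n)|^2$ comes from the set $||n|^2-k|\le k^\delta$. This set has $O(k^{2\delta})$ points. Bessel's inequality therefore gives
$$\#\{j:k_j=k\}\lesssim k^\varepsilon.\tag{2.4}$$
By Parseval's identity in both bases, the difference of the two counting functions is
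$$\sum_{\lambda_j\le\lambda<|n|^2}|\widehat{f_j}(n)|^2-\sum_{|n|^2\le\lambda<\lambda_j}|\widehat{f_j}(n)|^2.$$
By (1.1), (2.1) and (2.4), each sum is at most a constant times $\sum_{0\le k\le\lambda}\sum_{l\ge\lambda-1}\langle l\rangle^\varepsilon\langle l-k\rangle^{-2}\lesssim\lambda^{2\varepsilon}$. ∎

In particular, $\#J_N\lesssim N^2$ and $\sigma_M\lesssim\log(2M)$.

## 3. Counting in the eigenbasis

Define
$$\mathcal N(u_1,u_2,u_3)=u_1\overline{u_2}u_3-\langle u_1,u_2\rangle u_3-\langle u_3,u_2\rangle u_1,$$
so that $\mathcal N(u):=\mathcal N(u,u,u)=(|u|^2-2\|u\|_2^2)u$.

Fix frequencies $N_0,N_1,N_2,N_3$. We call $1,2,3$ the *input slots* and use the following notation:

* $N$ is the largest of the four frequencies;
* $\rho$ is the second largest of the four, divided by $N$;
* $P$ is the product of the two smallest of $N_1,N_2,N_3$.

For $\mathbf j\in\prod_{i=0}^3J_{N_i}$, put
$$\Gamma_{\mathbf j}=\langle\mathcal N(f_{j_1},f_{j_2},f_{j_3}),f_{j_0}\rangle=\int f_{j_0}f_{j_1}f_{j_2}f_{j_3}-\delta_{j_1j_2}\delta_{j_0j_3}-\delta_{j_2j_3}\delta_{j_0j_1},$$
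$$\Omega_{\mathbf j}=k_{j_0}-k_{j_1}+k_{j_2}-k_{j_3},\qquad h^\ell_{\mathbf j}=\Gamma_{\mathbf j}\mathbf 1_{\Omega_{\mathbf j}=\ell}.$$
For $E\subset\{0,1,2,3\}$, let
$$S_E=\sup_\ell\,\sup_{j_{E^c}}\sum_{j_E}|h^\ell_{\mathbf j}|.$$
Schur's test and the bound on $\#J_{N_i}$ give
$$\|h^\ell\|_{j_E\to j_{E^c}}^2\le S_ES_{E^c},\qquad S_{E\cup\{i\}}\lesssim N_i^2S_E.\tag{3.1}$$
The first bound also holds for any array dominated entrywise by $|h^\ell|$.

**Lemma 3.1.**

*(a) The sum of $|\Gamma_{\mathbf j}|$ over one index, with the other three fixed, is $O(N^\varepsilon)$. In particular, $S_\emptyset,S_i\lesssim N^\varepsilon$.*

*(b) $S_{ii'}\lesssim N^\varepsilon\min(N_i,N_{i'})$ for $i\ne i'$.*

*(c) $S_{02},S_{13}\lesssim N^\varepsilon\rho^2$.*

*Proof.* Let $R=(2N)^{40}$. By (1.1) and Hausdorff–Young, the part of $f_{j_i}$ with frequencies $|n|>R$ has $L^4$ norm $O(R^{-1/2+\varepsilon})$. Removing these parts changes $\Gamma_{\mathbf j}$ by $O(N^{-19})$. There are $O(N^8)$ indices $\mathbf j$, so this error is negligible.

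The Fourier symbol of $\mathcal N$ is $1-\delta_{n_1n_2}-\delta_{n_2n_3}$. Let $\mathcal S$ be the set of quadruples with $|n_i|\le R$ and $n_0+n_2=n_1+n_3$ on which the symbol is nonzero. In $\mathcal S$, if two entries whose indices have opposite parity coincide, then all four entries coincide. By (1.1), the truncated $\Gamma_{\mathbf j}$ is bounded by
$$N^\varepsilon\sum_{\mathbf n\in\mathcal S}\prod_{i=0}^3\langle a_i\rangle^{-1},\qquad a_i=|n_i|^2-k_{j_i}.\tag{3.2}$$

Summing the weights over $|a_i|\le R^2$ costs $O(\log^4R)$, so we may fix all $a_i$. Then $j_i$ determines $n_i$ up to $N^\varepsilon$ choices by (2.1), and $n_i$ determines $j_i$ up to $N^\varepsilon$ choices by (2.4). It therefore suffices to fix $n_{E^c}$ and count $n_E$. The condition $\Omega_{\mathbf j}=\ell$ fixes $|n_0|^2-|n_1|^2+|n_2|^2-|n_3|^2$.

Three entries of $\mathbf n$ determine the fourth. This proves (a), without using the condition on $\Omega_{\mathbf j}$.

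If $E=\{1,3\}$, then $n_1+n_3$ and $|n_1|^2+|n_3|^2$ are fixed. Hence $|n_1-n_3|^2$ is fixed, and there are $O(N^\varepsilon)$ choices. The same holds for $E=\{0,2\}$.

The other pairs are all like $E=\{2,3\}$. If $n_0=n_1$, there is one choice. Otherwise $n_3-n_2\ne0$ and $|n_3|^2-|n_2|^2$ are fixed, so $n_2$ lies on a fixed line. Also $|n_2|^2\in[a_2,a_2+4N_2^2]$. A line meets this annulus in at most two segments of length at most $2N_2$, whatever the value of $a_2$. So there are $O(N_2)$ choices, and likewise $O(N_3)$. This proves (b), and (c) when $\rho\ge\frac1{100}$.

Finally, let $\rho<\frac1{100}$ and $N_i=N$. In (3.2), either $|n_i|\le N/2$ or some other $|n_{i'}|\ge N/6$. In both cases one weight is $O(N^{-2})$. Summing over the other three vectors by (2.1) gives $|\Gamma_{\mathbf j}|\lesssim N^{-2+\varepsilon}$. By (2.4), the sums defining $S_{02}$ and $S_{13}$ have $O(N^\varepsilon(\rho N)^2)$ nonzero terms. This proves (c). ∎

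## 4. Quadrilinear estimates

Fix $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[-1,1]$. If $u_i=Q_{N_i}u_i$, write $u_i=\sum_ja_{i,j}(t)e^{-ik_jt}f_j$. Then $\|u_i\|_{Y^{0,b}}^2\sim\sum_j\|a_{i,j}\|_{H^b}^2$. Define
$$\Lambda=\int\chi\,\langle\mathcal N(u_1,u_2,u_3),u_0\rangle\,dt=\sum_{\mathbf j}\Gamma_{\mathbf j}\int\chi\,e^{it\Omega_{\mathbf j}}\,\overline{a_{0,j_0}}\,a_{1,j_1}\overline{a_{2,j_2}}\,a_{3,j_3}\,dt.$$
Let $\Lambda_\omega$ be the same sum with a multiplier $\omega_{\mathbf j}$ inserted.

**Lemma 4.1.** *We have*
$$|\Lambda_\omega|\lesssim N^\varepsilon P\,\sup_{\mathbf j}\frac{|\omega_{\mathbf j}|}{\langle\Omega_{\mathbf j}\rangle^{1/8}}\prod_{i=0}^3\|u_i\|_{Y^{0,3/8}},\tag{4.1}$$
$$|\Lambda|\lesssim N^\varepsilon\rho^2\prod_{i=0}^3\|u_i\|_{Y^{0,b}}\qquad(b>\tfrac12).\tag{4.2}$$

*Proof.* For $\Omega\neq0$ we have $|\int e^{it\Omega}F|\le\|F(\cdot+\pi/\Omega)-F\|_{L^1}$. Sobolev embedding gives $\|a(\cdot+y)-a\|_{L^4}\lesssim|y|^{1/8}\|a\|_{H^{3/8}}$. So each time integral is $O(\langle\Omega_{\mathbf j}\rangle^{-1/8}\prod_i\|a_{i,j_i}\|_{H^{3/8}})$.

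Fix the indices of the two lowest input frequencies, and apply Schur's test and Lemma 3.1(a) in the other two. Summing over the fixed indices by Cauchy–Schwarz costs $O(P)$. This proves (4.1).

For (4.2), apply Fourier inversion in time to each $a_{i,j}$ and decompose according to $\Omega_{\mathbf j}=\ell$. We have
$$\int\|\widehat a_{i,\cdot}(\tau)\|_{\ell^2}\,d\tau\lesssim\|u_i\|_{Y^{0,b}},\qquad\sup_\tau\sum_\ell|\widehat\chi(\tau+\ell)|\lesssim1.\tag{4.3}$$
It remains to use $\|h^\ell\|_{j_0j_2\to j_1j_3}\lesssim N^\varepsilon\rho^2$, which follows from (3.1) and Lemma 3.1(c). ∎

*Proof of Theorem 1(c).* Taking all $u_i=\chi e^{-itH}Q_N\phi$ in (4.2) gives
$$\|e^{-itH}Q_N\phi\|_{L^4([0,1]\times\mathbb T^2)}\lesssim N^\varepsilon\|\phi\|_2.$$
By Theorem 1(b), $\|Q_N\|_{L^2\to L^q}\lesssim N^{1+\varepsilon}$ for all $q<\infty$. Interpolate with $q$ large and sum over $N$.

For sharpness, let $\phi_N$ be an $L^2$-normalized bump supported in a ball of radius $1/N$. Then
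$$\|e^{-itH}\phi_N-\phi_N\|_2\lesssim|t|^{1/4}\|\phi_N\|_{H^{1/2}}\lesssim(|t|N^2)^{1/4}.$$
For $|t|\le cN^{-2}$, half of the mass therefore stays in the ball. By Hölder's inequality, the space-time $L^p$ norm is at least a constant times $N^{1-4/p}$. ∎

We next work in one of two settings.

* **(D)** $z=0$, $s_*=1$, and $\alpha\in(0,\frac12)$ is arbitrary.
* **(R)** $z=\chi(t)e^{-itH}\phi$ with $\phi$ distributed by $\mu$, $s_*=0.08$, and $\alpha=0.07$.

Write $z_N=Q_Nz$. The next proposition says that, inside $\Lambda$, the rough function $z$ behaves as if it had $s_*$ derivatives.

**Proposition 4.2.** *In each setting there is $\beta\in(\frac38,\frac12)$ such that for every $\varepsilon>0$ there is $A\ge1$ with the following properties. First, $\|z_N\|_{Y^{0,\beta}}\le AN^\varepsilon$. Second, for all frequencies and all $Z\subset\{1,2,3\}$, if $u_i=z_{N_i}$ for $i\in Z$ and the other $u_i=Q_{N_i}u_i$ are arbitrary, then*
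$$|\Lambda|\le AN^\varepsilon\rho^{s_*}P^\alpha\prod_{i\in Z}N_i^{-s_*}\prod_{i\notin Z}\|u_i\|_{Y^{0,\beta}}.\tag{4.4}$$
*In setting (R), the least such $A=A(\phi)$ has all moments finite under $\mu$.*

*Proof.* We first take $b>\frac12$ and $Z\ne\emptyset$. For $i\in Z$ we have $\widehat a_{i,j}(\tau)=g_jc_j(\tau)$, where $c_j$ does not depend on the Gaussians and $|c_j(\tau)|\lesssim N_i^{-1}\langle\tau\rangle^{-2}$. By (4.3),
$$|\Lambda|\lesssim\prod_{i\notin Z}\|u_i\|_{Y^{0,b}}\int\max_\ell\|T^{\ell,\tau_Z}\|\,d\tau_Z,\qquad T^{\ell,\tau_Z}=\sum_{j_Z}h^\ell_{\mathbf j}\prod_{i\in Z}\big(g_{j_i}c_{j_i}(\tau_i)\big)^\pm.$$
Here slot $2$ is conjugated, and $\|T\|$ is the norm as a multilinear form on the remaining $\ell^2$ spaces.

Only $O(N^2)$ values of $\ell$ occur. By Minkowski's inequality and the use of high moments, it suffices to estimate the moments of $\|T\|$ for fixed $\ell$ and $\tau_Z$. In Steps 1–3 we omit factors $N^\varepsilon$ and $\langle\tau_i\rangle^{-2}$, and bounds on random variables hold in every $L^p(\mu)$. As in (4.2), we always have $\|T\|\lesssim\rho^2$.

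*Step 1: $Z=\{r\}$.* Let $p,q$ be the other input slots, with $N_p\ge N_q$. Regard $T$ as a matrix from $j_0$ to $(j_p,j_q)$. Lemmas 2.1 and 3.1, with (3.1), give
$$\|T\|^2\lesssim N_r^{-2}(S_0S_{pqr}+S_{0r}S_{pq})\lesssim G:=\frac{N_q^2\min(N_p,N_r)}{N_r^2}+\frac{N_q}{N_r}.$$
We claim that $\min(1,G)\lesssim P^{3/4}/N_r$.

* If $N_r\ge N_p$, then $P=N_pN_q$ and $G\le(P^{3/4}/N_r)^2+P^{3/4}/N_r$.
* If $N_r<N_p$, then $P=N_qN_r$ and $\min(1,G)\lesssim(N_q^2/N_r)^{1/3}=P^{2/3}/N_r$.

Combining this with $\|T\|\lesssim\rho^2$, we get
$$\|T\|\lesssim\rho\min(1,G)^{1/4}\le\rho\min(1,G)^{1/12}\lesssim\rho P^{1/16}N_r^{-1/12}.$$

*Step 2: $Z=\{r,r'\}$ with $N_r\ge N_{r'}$.* Let $p$ be the remaining input slot, and regard $T$ as a matrix from $j_0$ to $j_p$. We have
$$S_0S_{prr'}+S_pS_{0rr'}+S_{0r}S_{pr'}+S_{0r'}S_{pr}\lesssim N_rN_{r'}^2.$$
By Lemma 2.1, the Wick-ordered part of $T$ has norm $O(N_r^{-1/2})$.

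A contraction occurs only if $2\in Z$ and $N_r=N_{r'}$. It is a deterministic matrix with entries $O(N_r^{-2}S_{rr'})=O(N_r^{-1})$, supported on $k_{j_0}-k_{j_p}=\ell$. By (2.4), its norm is $O(N_r^{-1})$. Thus $\|T\|\lesssim N_r^{-1/2}$.

*Step 3: $Z=\{1,2,3\}$.* Let $N_r$ be the largest input frequency. Now $T$ is a vector indexed by $j_0$. Bound the operator norms in Lemma 2.1 by Hilbert–Schmidt norms. The squared norm of the Wick-ordered part is then at most a constant times
$$\frac{S_\emptyset S_{0123}}{(N_1N_2N_3)^2}\lesssim\frac{S_{0r}}{N_r^2}\lesssim N_r^{-1}.$$
Consider a contraction of two slots $q,q'$ with common frequency $L$, and let $p$ be the third input slot. It has the form $N_p^{-1}\sum_{j_p}h'_{j_0j_p}g_{j_p}$, where
$$\sup|h'|\lesssim L^{-2}S_{qq'}\lesssim L^{-1},\qquad\sum_{j_0,j_p}|h'|\lesssim S_{0p}\lesssim N_p.$$
Its squared norm is therefore $O((LN_p)^{-1})=O(N_r^{-1})$. Again $\|T\|\lesssim N_r^{-1/2}$.

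*Step 4: interpolation.* In Steps 2 and 3 we have
$$\min(\rho^2,N_r^{-1/2})\le\rho N_r^{-1/4}\le\rho\prod_{i\in Z}N_i^{-1/12}.$$
So for every $Z$ and every $b>\frac12$, the norm of $\Lambda$ as a form on the spaces $Y^{0,b}$ is bounded in every $L^p(\mu)$ by a constant times
$$N^\varepsilon\rho P^{1/16}\prod_{i\in Z}N_i^{-1/12}.$$
The moments of $\|z_N\|_{Y^{0,1}}\sim\|Q_N\phi\|_2$ are bounded uniformly in $N$. By (4.1), the norm of $\Lambda$ on the spaces $Y^{0,3/8}$ is therefore $O(N^\varepsilon P)$ in every $L^p(\mu)$.

For fixed $\phi$, apply multilinear complex interpolation, with weight $\theta$ on the second bound and $b=\frac12+\frac\theta{16}$. The resulting exponent $\beta=(1-\theta)b+\frac38\theta$ is less than $\frac12$ and does not depend on $\varepsilon$.

In setting (R), take $\theta=\frac1{200}$. Then $\frac{1-\theta}{16}+\theta<0.07$ and $\frac{1-\theta}{12}>0.08$. To obtain one constant $A$, use these bounds with $\varepsilon/2$ and sum $N^{-\varepsilon/2}$ over all dyadic quadruples. In setting (D), interpolate (4.1) and (4.2) with $\theta=\alpha$. ∎

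## 5. A stability estimate

Fix one of the two settings and put $b=1-\beta>\frac12$. From now on $\varepsilon$ is a fixed small number, and $A$ is the corresponding constant. Define
$$[u]_s=\sup_NN^s\inf\big\{N^{-s_*}|c|+\|v\|_{Y^{0,\beta}}:\ Q_Nu=cz_N+v,\ c\in\mathbb C\big\}.$$
For $0\le s\le s_*$,
$$[v]_s\le\|v\|_{Y^{s,\beta}},\qquad[\Pi_Mz]_s\le1,\qquad[(1-\Pi_M)z]_s\le M^{s-s_*}.\tag{5.1}$$
Decompose $\mathcal N=\mathcal N_1+\mathcal N_2+\mathcal N_3$, where $\mathcal N_i$ collects the dyadic blocks in which $i$ is the first input slot carrying the largest input frequency.

**Lemma 5.1.** *For $2\varepsilon\le s\le s_*$,*
$$\|\chi\mathcal N_i(u_1,u_2,u_3)\|_{Y^{s-2\varepsilon,-\beta}}\lesssim A\,[u_i]_s\prod_{i'\ne i}[u_{i'}]_\alpha.$$

*Proof.* Normalize the three norms to one. By duality and (4.4), a block contributes $O(AN^\varepsilon\rho^{s_*}N_0^{s-2\varepsilon}N_i^{-s})$. If $N_0\ge N_i$, then $N=N_0$ and $\rho=N_i/N_0$. Otherwise $N=N_i$. In both cases the contribution is $O(AN^{-\varepsilon})$, which is summable. ∎

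Put
$$\mathcal N^\sharp(w;u)=\mathcal N_1(w,u,u)+\mathcal N_2(u,w,u)+\mathcal N_3(u,u,w).$$
This is real-linear in $w$, and $\mathcal N^\sharp(u;u)=\mathcal N(u)$. Its contribution to the $\mathcal H^s$ energy can be controlled with fewer than $s$ derivatives.

**Lemma 5.2.** *Let $\alpha<s<s_*$, $\gamma=\frac12\min(s-\alpha,s_*-s)$, and $\varepsilon\le\kappa\le\gamma/100$. There is a real-quadrilinear form $\mathcal E$ with*
$$|\mathcal E(w,w',u,u')|\lesssim A^2\|w\|_{Y^{s-\kappa,\beta}}\|w'\|_{Y^{s-\kappa,\beta}}[u]_{s-\kappa}[u']_{s-\kappa},$$
*such that for $w\in Y^{s+\kappa,\beta}$,*
$$\operatorname{Im}\int\chi\,\langle\mathcal N^\sharp(w;u),w\rangle_{\mathcal H^s}\,dt=\mathcal E(w,w,u,u).$$

*Proof.* By the proof of Lemma 5.1, the integral is an absolutely convergent sum of blocks $\Lambda_\omega$. In each block $\omega_{\mathbf j}=\lambda_{j_0}^s$, the function $w$ occupies slots $0$ and $i$, and $N=\max(N_0,N_i)$. Put
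$$K=P\,\frac{\max(N_0,N_i)}{\min(N_0,N_i)}.$$
We will symmetrize some of the blocks, and define $\mathcal E$ as the imaginary part of the resulting sum. In the bounds below, the four norms are normalized to one.

*Blocks with $K\ge N^{1/20}$.* By (4.4), such a block is bounded by a constant times
$$AN^{\varepsilon+2\kappa}\rho^{s_*}(N_0/N_i)^sP^{\alpha-s+\kappa}\le AN^{3\kappa}K^{-\gamma}\le AN^{-\gamma/50}.$$

*Blocks with $K<N^{1/20}$.* This condition forces both $N_0$ and $N_i$ to exceed the other two frequencies. So this set of blocks is invariant under $N_0\leftrightarrow N_i$ and under exchanging the other two frequencies. We claim that we may replace $\omega$ by a multiplier satisfying
$$|\omega_{\mathbf j}|\langle\Omega_{\mathbf j}\rangle^{-1/8}\lesssim N^{2s}(P/N)^{1/4}.\tag{5.2}$$

If $i=2$, then $\langle\Omega_{\mathbf j}\rangle\gtrsim N^2$, so (5.2) already holds.

Let $i=1$. The coefficient $\Gamma_{\mathbf j}$ is real and invariant under the simultaneous exchange $j_0\leftrightarrow j_1$, $j_2\leftrightarrow j_3$. Conjugating the sum therefore replaces $\lambda_{j_0}^s$ by $\lambda_{j_1}^s$. Hence its imaginary part is unchanged if we take $\omega_{\mathbf j}=\frac12(\lambda_{j_0}^s-\lambda_{j_1}^s)$. Now
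$$|\omega_{\mathbf j}|\lesssim N^{2s}\big(|\lambda_{j_0}-\lambda_{j_1}|/N^2\big)^{1/8},\qquad|\lambda_{j_0}-\lambda_{j_1}|\lesssim P^2\langle\Omega_{\mathbf j}\rangle,$$
which gives (5.2). The case $i=3$ is the same.

We also have $\|Q_Lu\|_{Y^{0,\beta}}\lesssim AL[u]_{s-\kappa}$ for dyadic $L$. By (4.1) and (5.2), each of these blocks is bounded by a constant times
$$A^2N^\varepsilon P^2\,N^{2s}(P/N)^{1/4}(N_0N_i)^{-s+\kappa}\le A^2N^{3\kappa-1/4}K^{9/4}\le A^2N^{-1/10}.$$
Both families of bounds are summable. ∎

We use two standard facts about Sobolev spaces in time. For $|\beta'|<\frac12$, multiplication by the indicator of an interval is uniformly bounded on $H^{\beta'}$, and is strongly continuous in the endpoints. Also, for $0\in I\subset[-1,1]$,
$$\|w\|_{Y^{s,b}(I)}\lesssim\|w(0)\|_{\mathcal H^s}+\|(i\partial_t-H)w\|_{Y^{s,-\beta}(I)}.\tag{5.3}$$

**Proposition 5.3.** *Let $\alpha<s<s'\le s_*$ and $0<\kappa\le\frac1{200}\min(s-\alpha,s'-s)$. If $\varepsilon$ is small enough, there is $C$ with the following property.*

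*Let $B\ge1$, $[U]_{s'}\le B$, and $I=[-\tau,\tau]$ with $\tau\le(CAB)^{-C}$. Let $M\le\infty$, where $\Pi_\infty=1$. Suppose that $w=\Pi_Mw\in Y^{s+\kappa,b}(I)$ solves*
$$i\partial_tw=Hw\pm\Pi_M\big(\mathcal N(U+w)-\mathcal N(U)\big)+F,$$
*and that $d:=\|w(0)\|_{\mathcal H^s}+\|F\|_{Y^{s+\kappa,-\beta}(I)}\le B$. Then*
$$\|w\|_{C(I;\mathcal H^s)}+\|w\|_{Y^{s-\kappa,b}(I)}\le Cd.$$

*Proof.* Choose $\beta'\in(\beta,\frac12)$, put $\vartheta=1-\beta/\beta'$, and require $2\varepsilon\le\vartheta\kappa$. Set
$$e=\|w\|_{C(I;\mathcal H^s)},\quad y=\|w\|_{Y^{s-\kappa,b}(I)},\quad x=\|\mathbf 1_Iw\|_{Y^{s-\kappa+2\varepsilon,\beta}},\quad L=A^2(B+x)^2.$$
Lemma 5.1 and (5.3) give $y\lesssim d+Lx$.

For the energy estimate, write
$$\mathcal N(U+w)-\mathcal N(U)=\mathcal N^\sharp(w;U+w)+\big[\mathcal N^\sharp(U;U+w)-\mathcal N^\sharp(U;U)\big].$$
In the bracket, the highest input frequency is carried by $U$. By Lemma 5.1, the bracket has norm $O(Lx)$ in $Y^{s'-2\varepsilon,-\beta}(I)$, and $s'-2\varepsilon\ge s+\kappa$.

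Pair the equation in $\mathcal H^s$ with $\mathbf 1_{[0,t]}w$ and take imaginary parts. This is justified coefficient by coefficient, and the sum converges because $w\in Y^{s+\kappa,b}(I)$. Lemma 5.2 then gives
$$e^2\lesssim d^2+dx+Lx^2.$$
Consequently,
$$e+y\lesssim d+Lx.\tag{5.4}$$

Interpolating between $Y^{s-\kappa,\beta'}$ and $Y^{s,0}$, we obtain
$$x\lesssim y^{1-\vartheta}(\tau^{1/2}e)^\vartheta\lesssim\tau^{\vartheta/2}(d+Lx).$$
The same inequalities hold on every smaller symmetric interval. The quantity $x$ is continuous in $\tau$ and tends to $0$ with $\tau$. As long as $x\le B$, we have $L\le4A^2B^2$, and the smallness of $\tau$ gives $x\lesssim\tau^{\vartheta/2}d$ and $x\le B/2$. By continuity this holds on $I$. Then $Lx\lesssim d$, and (5.4) concludes the proof. ∎

## 6. Proof of Theorem 2

Use setting (D) with $\alpha=s/8$, and put $\kappa=10^{-4}\min(s,1-s)$.

By (4.2), $Y^{s/2,b}(I)\subset L^4(I\times\mathbb T^2)$. In this class the cubic term is therefore an $L^{4/3}$ function, and mass is conserved: test the equation with $\Pi_Mu$ and let $M\to\infty$. Multiplication by $e^{\pm2it\|\phi\|_2^2}$ reduces the problem to
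$$i\partial_tu=Hu\pm\mathcal N(u).$$

*Existence and uniqueness.* Let $u_M$ solve $i\partial_tu_M=Hu_M\pm\Pi_M\mathcal N(u_M)$ with data $\Pi_M\phi$. Apply Proposition 5.3 with exponents $(s,1)$ and $U=F=0$. It bounds $u_M$ in $C(I;\mathcal H^s)\cap Y^{s-\kappa,b}(I)$, uniformly in $M$, with $\tau=\tau(R)$.

Let $M'\ge M$, and let $u'_{M'}$ be the corresponding solution for data $\phi'$ in the same ball. Apply Proposition 5.3 with exponents $(s/4,s/2)$, projection $\Pi_{M'}$, and
$$U=\mathbf 1_Iu_M,\qquad w=u'_{M'}-u_M,\qquad F=\pm(\Pi_{M'}-\Pi_M)\mathcal N(u_M).$$
Lemma 5.1 bounds $F$ by $O_R(M^{-s/8})$ in the required norm. After decreasing $\tau(R)$, we obtain
$$\|u'_{M'}-u_M\|_{Y^{s/4-\kappa,b}(I)}\lesssim_R\|\phi-\phi'\|_{\mathcal H^s}+M^{-s/8}.$$
By interpolation, $u_M$ converges in $Y^{s-2\kappa,b}(I)$, and the limit $u$ depends continuously on $\phi$ in this norm. By Lemma 5.1, $u$ is a solution. Uniqueness follows from Proposition 5.3 with exponents $(s/4,s/2)$, $M=\infty$ and $d=0$, applied on successive short intervals.

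*Continuity in $\mathcal H^s$.* Lemma 5.2, with $2\kappa$ in place of $\kappa$, gives
$$\|u_M(t)\|_{\mathcal H^s}^2=\|\Pi_M\phi\|_{\mathcal H^s}^2+E_t(u_M).$$
Here $E_t(u)$ is, up to sign, $2\mathcal E$ evaluated at four copies of $\mathbf 1_{[0,t]}u$. It is jointly continuous in $t$ and $u\in Y^{s-2\kappa,b}(I)$. Weak lower semicontinuity gives
$$\|u(t)\|_{\mathcal H^s}^2\le\|\phi\|_{\mathcal H^s}^2+E_t(u).$$
Decrease $\tau$ so that the construction also applies to data of the size of $u(t)$. Solving from time $t$ back to time $0$, and using uniqueness, gives the reverse inequality.

Thus $(t,\phi)\mapsto u(t)$ is weakly continuous in $\mathcal H^s$ and has continuous norm. It is therefore strongly continuous. Since $I$ is compact, Theorem 2 follows. ∎

## 7. Proof of Theorem 3

### 7.1. The measure

Put
$$G_M(x,y)=\sum_{\lambda_j<4M^2}\lambda_j^{-1}f_j(x)f_j(y),\qquad W_M(x)=G_M(x,x)-\sigma_M.$$
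With Wick products taken under $\mu$, direct expansion gives
$$2V_M=\int\big(:\!|\Pi_Mu|^4\!:+\,4W_M:\!|\Pi_Mu|^2\!:+\,2W_M^2\big)\,dx.\tag{7.1}$$

Let $\delta>0$. The kernel $G_M-G_{M/2}$ is $O(M^{-1})$ in $L^2$ by orthogonality, and $O(M^\delta)$ in $L^8$ by Theorem 1(b). It is therefore $O(M^{-1/3+\delta})$ in $L^4$. By Lemma 3.1(b),
$$\|W_M-W_{M/2}\|_2^2=\sum_{j,j'\in J_M}\frac{\Gamma_{jjj'j'}+\delta_{jj'}}{\lambda_j\lambda_{j'}}\lesssim M^{-1+\delta}.$$

For $M\le M'$, the covariance of the quartic terms in (7.1) at levels $M$ and $M'$ is $4\iint G_M^4$. For a fixed real $W\in L^2$, the covariance of $\int W:\!|\Pi_Mu|^2\!:$ and $\int W:\!|\Pi_{M'}u|^2\!:$ is $\iint W(x)W(y)G_M^2$. The bounds above and hypercontractivity therefore give
$$\|V_{M'}-V_M\|_{L^p(\mu)}\lesssim p^2M^{-1/8}\qquad(p\ge2).$$
Also $V_M\ge-\sigma_M^2\ge-C\log^2(2M)$.

Nelson's argument now applies. For large $\lambda$, choose $M\ge e^{c\sqrt\lambda}$ with $\sigma_M^2\le\lambda-1$. Then
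$$\mu(V_{M'}<-\lambda)\lesssim\exp(-cM^{1/16})\quad\text{for all }M'.$$
So $e^{-V_M}$ is bounded in every $L^p(\mu)$, $p<\infty$, and converges in these spaces to a strictly positive limit. This proves (a).

### 7.2. Local comparison

Use setting (R), with $\kappa=10^{-5}$ and $\varepsilon$ small. Let $\Phi_M(t)$ be the flow of
$$i\partial_tu=Hu+\Pi_M\mathcal N(\Pi_Mu).$$
Suppose $A(\phi)\le a$. Let $I=[-\tau,\tau]$ with $\tau=(Ca)^{-C}$ and $C$ large.

Write $u_M=\Pi_M\Phi_M(t)\phi=\Pi_Mz+v_M$ on $I$. Apply Proposition 5.3 to $w=v_M$, with exponents $(0.078,0.08)$, $U=\Pi_Mz$ and $F=\Pi_M\mathcal N(U)$. By (5.1) and Lemma 5.1, we have $d\lesssim a$. Hence
$$\|v_M\|_{Y^{0.077,b}(I)}\lesssim a.$$

Now put $s=0.074$. Let $M'\ge M$, and let $r\in\Pi_{M'}L^2$ satisfy $\|r\|_{\mathcal H^s}\le1$. The difference $w=\Phi_{M'}(t)(\phi+r)-\Phi_M(t)\phi$ satisfies the equation of Proposition 5.3 with projection $\Pi_{M'}$, data $r$, and
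$$U=\Pi_{M'}z+\mathbf 1_Iv_M,\qquad F=\Pi_{M'}\big(\mathcal N(U)-\mathcal N(u_M)\big)+(\Pi_{M'}-\Pi_M)\mathcal N(u_M).$$
By (5.1) and Lemma 5.1, $\|F\|_{Y^{0.075,-\beta}(I)}\lesssim a^4M^{-1/1000}$. Proposition 5.3 with exponents $(0.074,0.077)$ gives
$$\|\Phi_{M'}(t)(\phi+r)-\Phi_M(t)\phi\|_{C(I;\mathcal H^s)\cap Y^{0.073,b}(I)}\le C\|r\|_{\mathcal H^s}+Ca^4M^{-1/1000}.\tag{7.2}$$

### 7.3. Global convergence

On the range of $\Pi_M$, both $\Phi_M$ and $\Psi_M$ are finite-dimensional Hamiltonian flows. They conserve the mass and $\langle Hu,u\rangle+V_M(u)$. On the remaining modes they rotate independent complex Gaussians. So both flows are global and, by Liouville's theorem, preserve $\nu_M$.

Fix $T,a\ge1$, and let
$$\Sigma_M=\{\phi:A(\Phi_M(l\tau)\phi)\le a\text{ for all integers }|l|\le T/\tau+1\}.$$
The densities $d\nu_M/d\mu$ are bounded in $L^2(\mu)$, and $A$ has all moments. By invariance,
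$$\nu_M(\Sigma_M^c)\lesssim T\tau^{-1}\mu(A>a)^{1/2}\le C_T/a.$$
By part (a), the set of $\phi$ lying in infinitely many $\Sigma_M$ has $\nu$-measure at least $1-C_T/a$.

Take such a $\phi$, and a large $M$ with $\phi\in\Sigma_M$. Apply (7.2) successively, forward and backward in time, with base point $\Phi_M(l\tau)\phi$ and
$$r=\Phi_{M'}(l\tau)\phi-\Phi_M(l\tau)\phi\in\Pi_{M'}L^2.$$
The number of steps does not depend on $M$, so $\|r\|_{\mathcal H^s}\le1$ at every step when $M$ is large. On each interval $I_l=l\tau+I$ we get
$$\sup_{M'\ge M}\|\Phi_{M'}(t)\phi-\Phi_M(t)\phi\|_{C(I_l;\mathcal H^s)\cap Y^{0.073,b}(I_l)}\le C_{a,T}M^{-1/1000}.\tag{7.3}$$
This holds for infinitely many $M$, so the whole sequence $\Phi_M(t)\phi-e^{-itH}\phi$ is Cauchy in these norms.

Let $a\to\infty$ and then $T\to\infty$. For $\nu$-almost every $\phi$, we obtain a function $\tilde u\in e^{-itH}\phi+C(\mathbb R;\mathcal H^s)$ such that $\Phi_M(t)\phi-\tilde u(t)\to0$ in $\mathcal H^s$, locally uniformly in $t$.

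The quantity
$$\mathfrak m_M=\|\Pi_M\phi\|_2^2-\sigma_M=\sum_{\lambda_j<4M^2}\lambda_j^{-1}(|g_j|^2-1)$$
is an $L^2$-bounded martingale, so it converges almost surely to some $\mathfrak m$. By mass conservation,
$$\Psi_M(t)\phi=e^{-2it\mathfrak m_M}\Pi_M\Phi_M(t)\phi+(1-\Pi_M)e^{-itH}\phi.$$
Almost surely $\phi\in\mathcal H^{-\delta}$ for every $\delta>0$. So $\Psi_M(t)\phi$ converges to $u=e^{-2it\mathfrak m}\tilde u$ as claimed. Since $s>\frac1{14}$, the regularity statement in (b) follows too.

### 7.4. The equation

Fix $a$, $T$ and one $M_0$ with $\phi\in\Sigma_{M_0}$ as above. On $I_l$, let $z$ be the linear solution with data $\Phi_{M_0}(l\tau)\phi$ at time $l\tau$. For $M\ge M_0$ we have $\Phi_M(t)\phi=z+v_M$ with $v_M=\Pi_Mv_M$. By (7.3), $v_M$ converges in $Y^{0.073,b}(I_l)$.

By (5.1) and Lemma 5.1, the sequences $\mathcal N(\Pi_M\tilde u)$ and $\Pi_M\mathcal N(\Pi_M\Phi_M(t)\phi)$ converge in $Y^{0,-\beta}(I_l)$ to the same limit. The second sequence equals $(i\partial_t-H)\Phi_M(t)\phi$. Hence
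$$\mathcal N(\Pi_M\tilde u)\to(i\partial_t-H)\tilde u\quad\text{in }\mathcal D'(\mathbb R;\mathcal H^{-3}).$$

The functions $\tilde u(t)$ and $\Phi_M(t)\phi$ are bounded in $\mathcal H^{-s}$, and their difference tends to $0$ in $\mathcal H^s$. With mass conservation for $\Phi_M$, this gives $\|\Pi_M\tilde u(t)\|_2^2-\sigma_M\to\mathfrak m$, locally uniformly in $t$. Therefore
$$(|\Pi_Mu|^2-2\sigma_M)\Pi_Mu=e^{-2it\mathfrak m}\mathcal N(\Pi_M\tilde u)+2\big(\|\Pi_Mu\|_2^2-\sigma_M\big)\Pi_Mu\ \longrightarrow\ (i\partial_t-H)u.$$
This completes the proof of (b).

### 7.5. Invariance

Work in $H^{-1/2}$. For bounded continuous $F$, parts (a) and (b) give
$$\int F\circ\Psi(t)\,d\nu=\lim_M\int F\circ\Psi_M(t)\,d\nu_M=\lim_M\int F\,d\nu_M=\int F\,d\nu.$$
So $\Psi(t)$ preserves $\nu$.

Under $\nu$, the law of $\Psi_M(t')\phi$ tends to $\nu$ in total variation. Consequently
$$\Psi_M(t)\Psi_M(t')\phi-\Psi(t)\Psi_M(t')\phi\to0\quad\text{in probability}.$$
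By Lusin's theorem, $\Psi(t)$ is continuous on compact sets of $\nu$-measure arbitrarily close to $1$. Hence $\Psi(t)\Psi_M(t')\phi\to\Psi(t)\Psi(t')\phi$ in probability. Passing to the limit in $\Psi_M(t+t')=\Psi_M(t)\Psi_M(t')$ proves (c). ∎
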